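\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\Sym}{\mathop{\mathrm{Sym}}\nolimits}
\newcommand{\End}{\mathop{\mathrm{End}}\nolimits}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\Gr}{\mathop{\mathrm{Gr}}\nolimits}
\newcommand{\Sp}{\mathop{\mathrm{Sp}}\nolimits}
\newcommand{\re}{\mathop{\mathrm{Re}}\nolimits}
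\newcommand{\id}{\mathrm{id}}
\newcommand{\ram}{\mathrm{ram}}

\begin{document}

\title{The Prym locus in $\cA_6$ is a component of the singular locus
of a cusp form of weight 14}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give explicit equations for Prym varieties of dimension~$6$, the
first dimension in which not every principally polarised abelian
variety is a limit of Pryms. The Prym locus is an irreducible component
of the singular locus of a theta series of the Leech lattice, and it
agrees with that singular locus as a scheme at the Prym variety of
every \'etale double cover of a curve of genus~$7$ with no~$g^1_4$.
\end{abstract}

\section{Introduction}\label{intro}

Let $\cR_g$ be the moduli space of connected \'etale double covers of
complex curves of genus~$g$. The Prym map $p_g\colon\cR_g\to\cA_{g-1}$
is dominant for $g\le6$, which is why parametrisations of $\cR_g$ give
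parametrisations of $\cA_{g-1}$. Donagi \cite{Donagi} obtained the
unirationality of $\cA_5$ in this way, and Izadi, Lo~Giudice and
Sankaran \cite{ILS} proved that $\cR_5$ is unirational and recovered
Clemens's theorem on $\cA_4$. For $g\ge7$ the map is not dominant, and
one would like equations for its image. This is the Prym--Schottky
problem. Its first case is the image of $\cR_7$, which has dimension
$18$ in the $21$-dimensional space~$\cA_6$.

The first case of the corresponding problem for Jacobians is solved by
Schottky's cusp form of weight~$8$ on $\cA_4$: see Igusa \cite{Igusa}.
In every genus Farkas, Grushevsky and Salvati Manni \cite{FGSM} have
given explicit equations whose zero locus has the Jacobian locus as a
component. Such a result is called a weak solution.

For Pryms there are geometric criteria. Debarre \cite{Debarre} showed
that in dimension at least~$7$ the Prym locus is a component of an
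Andreotti--Mayer locus. This fails in dimension~$6$, where the
corresponding locus is a divisor. Grushevsky and Krichever \cite{GK}
characterised Pryms by the existence of a symmetric pair of quadrisecant
planes of the Kummer variety. As far as we know, no explicit modular
equations have been given that cut out the Prym locus in $\cA_6$, even
as a component.

In this paper we find such equations (Theorem~\ref{main}). Let $\Lambda$
be the Leech lattice and consider the cusp form of weight~$14$
\[
\chi(\tau)=\sum_{x\in\Lambda^6}P(x)\exp\Big(\pi i\sum_{k,m}(x_k\cdot x_m)\tau_{km}\Big),
\]
where $P$ is a harmonic polynomial of degree~$12$ written down in
Section~\ref{leech}. We prove that the Prym locus is an irreducible
component of the locus
\[
\chi=0,\qquad \partial\chi/\partial\tau_{km}=0\quad(1\le k\le m\le 6).
\]
Moreover these equations generate its ideal at every Prym variety that
comes from a curve with no $g^1_4$. This is a weak solution in the sense
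above: we do not decide whether there are other components.

Theta series of this kind were used by Dittmann, Salvati Manni and
Scheithauer \cite{DSMS} to show that $\cA_6$ has non-negative Kodaira
dimension. We repeat the construction because we need to know that one
particular Fourier coefficient is nonzero. This follows from a
congruence modulo~$19$, of the type that occurs in the work of
B\"ocherer and Nagaoka \cite{BN} on the theta operator.

The proof then has three steps. In Section~\ref{nikulin} we show that
$\chi$ is singular along the Prym locus. This is a degree count of a
familiar kind (compare \cite{FP}, \cite{GSM}), on pencils found by
Farkas and Verra \cite{FV}. Wang's recent study \cite{Wang} of the
Kodaira dimension of $\cA_6$ also refers to \cite{FV}; we use nothing
from it, and the main point of the present paper is the converse
direction. In Section~\ref{degeneration} we show that the Hessian of
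$\chi$ has rank~$3$ at some Prym variety, by degenerating to a union of
rational curves. The leading term of $\chi$ there has at most eleven
monomials, and the first step determines it almost completely. In
Section~\ref{discriminant} a divisor class computation shows that the
rank can drop only for curves with a~$g^1_4$.

\section{A theta series of the Leech lattice}\label{leech}

A cusp form of weight $14$ for $\Sp_{12}(\ZZ)$ on the Siegel space
$\HH_6$ has an expansion
\[
\chi(\tau)=\sum_T a(T)\exp(\pi i\tr T\tau),
\]
where $T$ runs over the positive definite even symmetric $6\times6$
matrices. The weight being even, $a(T)$ depends only on the isometry
class of the lattice with Gram matrix~$T$. We write $E_6(2)$ for the
root lattice $E_6$ with its form doubled.

\begin{definition}
A cusp form is rootless if $a(T)=0$ whenever the lattice $T$ contains a
vector of norm~$2$.
\end{definition}

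Choose a basis of the Leech lattice $\Lambda$. On $\bigwedge^*\Lambda$
let $\epsilon_a$ be exterior multiplication by the $a$th basis vector,
and let $\iota_a$ be contraction with the $a$th vector of the dual
basis. For $B\in\End(\bigwedge^k\Lambda)$ put
\[
c(B)=\sum_a\iota_aB\epsilon_a\in\End({\textstyle\bigwedge^{k-1}}\Lambda),
\qquad
l(B)=\sum_a\epsilon_aB\iota_a\in\End({\textstyle\bigwedge^{k+1}}\Lambda).
\]
These operations do not depend on the basis. Fix any
$A\in\End(\bigwedge^6\Lambda)$ of trace~$1$, for instance a diagonal
matrix unit, and define
\[
h=\binom{19}{6}\sum_{j=0}^6\frac{(-1)^j\,13!}{j!\,(13+j)!}\;l^jc^j(A).
\]

\begin{lemma}\label{tracefree}
We have $c(h)=0$. The entries of $h$ lie in $\ZZ_{(19)}$, and
$h\equiv\id\pmod{19}$.
\end{lemma}

\begin{proof}
From $\iota_a\epsilon_b+\epsilon_b\iota_a=\delta_{ab}$ we get
$cl-lc=24-2k$ on $\End(\bigwedge^k\Lambda)$. By induction
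$cl^j-l^jc=j(25-2k-j)l^{j-1}$ there. Taking $k=6-j$ gives
\[
c\,l^jc^j(A)=l^jc^{j+1}(A)+j(13+j)\,l^{j-1}c^j(A),
\]
so the sum defining $c(h)$ telescopes to zero. Since $c^6(A)=6!\tr A$
and $l^6(1)=6!\,\id$, the term $j=6$ of $h$ is the identity. For $j\le5$
the denominator $j!\,(13+j)!$ is prime to $19$, while $19$ divides
$\binom{19}{6}$.
\end{proof}

For $x=(x_1,\dots,x_6)\in(\Lambda\otimes\CC)^6$ we put
\[
P(x)=\big\langle h(x_1\wedge\dots\wedge x_6),\,x_1\wedge\dots\wedge x_6\big\rangle,
\]
using the form on $\bigwedge^6\Lambda$ induced by that on $\Lambda$. Let
$r(T)$ be the number of $x\in\Lambda^6$ with Gram matrix~$T$.

\begin{proposition}\label{form}
The series $\chi$ of the introduction, formed with this polynomial~$P$,
is a rootless cusp form of weight~$14$, and
\[
a(T)\equiv r(T)\det T\pmod{19}.
\]
\end{proposition}

\begin{proof}
We have $P(xg)=(\det g)^2P(x)$ for $g\in\mathrm{GL}_6(\CC)$. The
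Laplacian of $P$ in the variable $x_1$ is $2\langle c(h)x',x'\rangle$,
where $x'=x_2\wedge\dots\wedge x_6$. This is zero, and the same holds
for the other variables. The theta series of an even unimodular lattice
of rank $24$ with such a harmonic coefficient is a modular form of
weight $12+2$: see \cite{Freitag}. It is a cusp form because $P$
vanishes when the $x_k$ are dependent, and it is rootless because
$\Lambda$ has no vectors of norm~$2$. Finally
$P(x)\equiv\det(x_k\cdot x_m)\pmod{19}$ on $\Lambda^6$, by
Lemma~\ref{tracefree}.
\end{proof}

\begin{lemma}\label{E6}
For this form $a(E_6(2))\ne0$.
\end{lemma}

\begin{proof}
Let $T$ have diagonal entries $4$, let $T_{45}=T_{46}=0$, and let all
other entries above the diagonal be~$2$. Then $\frac12T$ is a root
lattice of rank~$6$ and determinant~$3$. So $T\cong E_6(2)$ and
$\det T=192$.

There are $196560\cdot4600\cdot891$ triples $(x_1,x_2,x_3)$ of minimal
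vectors of $\Lambda$ with mutual products~$2$, and the automorphism
group of $\Lambda$ permutes them transitively: see
\cite[Chapters 10 and 14]{CS} and \cite{CK}. In the usual coordinates,
in which the form is $\frac18\sum v_i^2$, take
\[
x_1=(4,4,0,0^{21}),\qquad x_2=(4,0,4,0^{21}),\qquad x_3=(0,4,4,0^{21}).
\]
A minimal vector having product $2$ with all three begins $(2,2,2)$. It
is therefore supported on one of the $21$ octads containing the first
three places, and its other five entries are $\pm2$, with an even number
of minus signs. This gives $336$ choices for~$x_4$.

Two of these octads meet in exactly four places. So two of the $336$
vectors are orthogonal if and only if they have the same octad and
differ in four signs. Thus five of them are orthogonal to $x_4$, and any
two of those five have product~$2$. Hence
\[
r(T)=196560\cdot4600\cdot891\cdot336\cdot5\cdot4,
\]
which is prime to $19$. Now apply Proposition~\ref{form}.
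\end{proof}

From now on $\chi$ may be any rootless cusp form of weight $14$ with
$a(E_6(2))\neq0$. Nothing else about it will be used.

\section{Pencils on Nikulin surfaces}\label{nikulin}

Let $\cP\subset\HH_6$ be the inverse image of the closure of
$p_7(\cR_7)$ in $\cA_6$. Let $\cU$ be the smooth stack of admissible
double covers $\tilde C\to C$ of irreducible stable curves of genus~$7$,
and let $\pi\colon\cU\to\overline\cM_7$ be the forgetful map. We recall
some facts from \cite{FL}.

The boundary of $\cU$ consists of three irreducible divisors. On
$\Delta''$ the cover is of Wirtinger type, on $\Delta'$ it is \'etale
but not of Wirtinger type, and on $\Delta^\ram$ it is ramified at the
node. We have $\pi^*\delta_0=\delta'+\delta''+2\delta^\ram$. The map
$\pi$ has degree $2^{14}-1$, and $\Delta'$, $\Delta''$, $\Delta^\ram$
have degrees $2^{13}-2$, $1$, $2^{12}$ over $\Delta_0$. If $\EE$ is the
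anti-invariant part of the Hodge bundle of $\tilde C$, which has
rank~$6$, then
\begin{equation}\label{classes}
c_1(\EE)=\lambda-\tfrac14\delta^\ram,\qquad
K_{\cU}=13\lambda-2\delta'-2\delta''-3\delta^\ram.
\end{equation}

At a general point of $\Delta''$ or $\Delta^\ram$ the Prym period matrix
$\tau$ is holomorphic. At a general point of $\Delta'$, with local
equation $t=0$, we may choose the homology basis so that
$\tau_{11}-\frac1{2\pi i}\log t$ and all the other entries are
holomorphic. In each case the normalised Prym differentials form a frame
of~$\EE$. (See also \cite{GSM}.) Put
\[
\cL=(\det\EE)^{14}\otimes\cO(-2\Delta').
\]

\begin{lemma}\label{derivatives}
Let $m\ge0$ and suppose that all derivatives of $\chi$ of order less
than $m$ vanish on $\cP$. Then the derivatives of order $m$ define a
section of $\Sym^m(\Sym^2\EE)\otimes\cL$ on~$\cU$.
\end{lemma}

\begin{proof}
The cotangent bundle of $\cA_6$ is the symmetric square of its Hodge
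bundle. Differentiate the transformation law of $\chi$ $m$ times. The
terms involving lower derivatives vanish on $\cP$, so we obtain a
section of the stated bundle over $\cR_7$. It is holomorphic at general
points of $\Delta''$ and $\Delta^\ram$. Every $T$ with $a(T)\neq0$ has
$T_{11}\ge4$, so $\chi$ and all its derivatives are divisible by
$\exp(2\pi i\tau_{11})^2$. This gives the double zero along $\Delta'$.
The section extends over the remaining set, which has codimension~$2$,
by Hartogs' theorem.
\end{proof}

A Nikulin surface is a K3 surface $S$ with eight disjoint smooth
rational curves whose sum is divisible by $2$ in the Picard group. The
double cover branched along them blows down to a K3 surface $\tilde S$
with a symplectic involution, and it induces an \'etale double cover of
any curve $C\subset S$ disjoint from the eight curves. The following is
\cite[Theorem~0.2 and Proposition~1.4]{FV}.

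\begin{proposition}\label{pencil}
A general point of $\cR_7$ arises in this way. A general pencil in $|C|$
gives a map $\Xi\colon\PP^1\to\cU$ with
\[
\Xi\cdot\lambda=8,\qquad\Xi\cdot\delta'=44,\qquad\Xi\cdot\delta''=0,
\qquad\Xi\cdot\delta^\ram=8.
\]
\end{proposition}

\begin{lemma}\label{hodge}
We have $\Xi^*\EE\cong\cO(1)^{\oplus6}$ and $\deg\Xi^*\cL=-4$.
\end{lemma}

\begin{proof}
The covers $\tilde C$ form a divisor in $\tilde S\times\PP^1$, with
relative dualising sheaf the restriction of
$\cO(\tilde C)\boxtimes\cO(1)$. Since $H^1(\cO_{\tilde S})=0$, their
Hodge bundle is the quotient of
$H^0(\tilde S,\cO(\tilde C))\otimes\cO(1)$ by the line bundle generated
by the equation of the divisor. That equation and the $2$-form of
$\tilde S$ are both invariant. So the anti-invariant part is
$H^0(\tilde S,\cO(\tilde C))^-\otimes\cO(1)$. Hence
$\deg\Xi^*\cL=14\cdot6-2\cdot44=-4$.
\end{proof}

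\begin{proposition}\label{singular}
The form $\chi$ and its first derivatives vanish on $\cP$.
\end{proposition}

\begin{proof}
By Lemma~\ref{hodge}, $\Xi^*(\Sym^m(\Sym^2\EE)\otimes\cL)$ is a sum of
line bundles of degree $2m-4$. For $m=0$ and $m=1$ it has no nonzero
sections. The curves $\Xi$ cover a dense subset of $\cR_7$, so we may
apply Lemma~\ref{derivatives} first with $m=0$ and then with $m=1$.
\end{proof}

\section{A degenerate double cover}\label{degeneration}

Let $\Gamma$ be the trivalent graph with vertices $v_i$ for
$i\in\ZZ/18$ and $w_k$ for $k\in\ZZ/6$, in which $v_i$ is joined to
$v_{i-1}$, $v_{i+1}$ and $w_{i\bmod6}$. It has $24$ vertices and $36$
edges, hence genus~$13$. Adding $1$ to all indices gives an automorphism
$\rho$ of order $18$, and $\iota=\rho^9$ acts freely.

We order the neighbours of $v_i$ cyclically as $(v_{i-1},w_i,v_{i+1})$
and those of $w_k$ as $(v_k,v_{k+6},v_{k+12})$. For each vertex take a
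copy of $\PP^1$ with three marked points, one for each edge. At a marked
point use as local coordinate the M\"obius function with values $0$,
$1$, $\infty$ at that point and the two following it. For small $t>0$,
glue the two coordinate discs belonging to each edge by $uu'=t$. The
result is a smooth curve $\tilde C_t$ of genus $13$ on which $\rho$
acts. The involution $\iota$ acts freely, so
$\tilde C_t\to\tilde C_t/\iota$ is a point of~$\cR_7$.

Let $X\subset H_1(\Gamma,\ZZ)$ be the lattice of anti-invariant cycles,
thought of as flows along the edges. If $z_i$ is the flow from $v_i$ to
$v_{i+1}$, then $z_{i+9}=-z_i$, and the flow from $v_i$ to $w_i$ is
$z_{i-1}-z_i$. Conservation at the $w_k$ says that
$z_i+z_{i+6}+z_{i+12}$ is independent of $i$, and by anti-invariance it
is then zero. Put $e_i=(-1)^iz_i$, regarded as an element of the dual
lattice $X^*$. Then $X^*$ is generated by the $e_i$, $i\in\ZZ/9$, with
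relations
\[
e_i+e_{i+3}+e_{i+6}=0.
\]
In other words $X^*=\ZZ[\zeta]$, with $\zeta$ a primitive ninth root of
unity and $e_i=\zeta^i$. Up to sign, the $18$ pairs of conjugate edges
give the linear forms $e_i$ and $e_i+e_{i+1}$. Define a positive
definite form on $X$ by
\[
Q=\sum_{i\in\ZZ/9}\big(e_i^2+(e_i+e_{i+1})^2\big).
\]

\begin{lemma}\label{periods}
The Prym variety of $\tilde C_t$ has a period matrix $\tau_t$, a
symmetric form on $X$, which is $\rho$-invariant modulo integral forms
and satisfies
\[
\tau_t-\frac{\log t}{2\pi i}\,Q\longrightarrow\sigma_0\qquad(t\to0),
\]
where $\sigma_0$ takes values in $\frac12\ZZ$.
\end{lemma}

\begin{proof}
A flow $z\in X$ determines an anti-invariant holomorphic differential
$\omega_z$ on $\tilde C_t$, whose period around the neck belonging to an
edge is the flow through that edge. Since $\iota$ acts freely on the
connected graph $\Gamma$, every $z'\in X$ is of the form
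$\gamma-\iota\gamma$ with $\gamma\in H_1(\Gamma,\ZZ)$. Lift $\gamma$ to
a cycle on $\tilde C_t$. The usual description of Prym periods
\cite[Chapter~V]{Fay} is
\[
\tau_t(z,z')\equiv\int_\gamma\omega_z\pmod\ZZ.
\]
This is $\rho$-invariant because $\rho$ is an automorphism of the cover.

Now use the standard asymptotics of periods under plumbing
(\cite[Chapter~III]{Fay}, \cite{HN}). On each component $2\pi i\omega_z$
tends to $d\log f$, with $f=u^m(1-u)^n$ for some integers $m$, $n$. Each
passage of $\gamma$ through a neck contributes $\log t$ times the flow
$z$ through that neck. The finite part of $2\pi i\int_\gamma\omega_z$ is
a sum of logarithms of leading coefficients of the functions $f$ at the
marked points. The three local coordinates are $u$, $(u-1)/u$ and
$1/(1-u)$, so all these leading coefficients are $\pm1$. Adding over
conjugate edges gives
\[
\exp\big(2\pi i\tau_t(z,z')\big)=\pm\,t^{Q(z,z')}(1+o(1)),
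\]
as required.
\end{proof}

In these coordinates a Fourier index $T$ is an even form on $X^*$, and
$\tr TQ$ is the sum of the norms of the $18$ vectors $e_i$ and
$e_i+e_{i+1}$. So $\tr TQ\ge72$ whenever $a(T)\ne0$. Next we find the
cases of equality. For $j=(j_0,j_1,j_2)\in\ZZ^3$, with indices read
modulo~$3$, let $T_j$ be the form with $T_j(e_i,e_i)=4$ and
\[
T_j(e_i,e_{i+1})=T_j(e_i,e_{i+3})=-2,\quad
T_j(e_i,e_{i+4})=1-j_i,\quad T_j(e_i,e_{i+7})=1+j_i.
\]
The action of $\rho$ permutes the $j_i$ cyclically.

\begin{lemma}\label{face}
If $a(T)\neq0$ and $\tr TQ=72$ then $T=T_j$, where up to cyclic
permutation $j$ is one of
\[
(0,0,0),\quad(1,0,0),\quad(1,1,0),\quad(1,1,1),\quad(1,1,-1).
\]
Furthermore $T_{(1,0,0)}\cong T_{(1,1,0)}$, and
$T_{(1,1,1)}\cong T_{(1,1,-1)}\cong E_6(2)$.
\end{lemma}

\begin{proof}
All $18$ vectors have norm $4$. Hence $T(e_i,e_{i+1})=-2$, and the
relation $e_i+e_{i+3}+e_{i+6}=0$ gives $T(e_i,e_{i+3})=-2$. The products
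of $e_i,e_{i+3},e_{i+6}$ with $e_{i+1},e_{i+4},e_{i+7}$ form a
$3\times3$ matrix with constant diagonal whose rows and columns sum to
zero. Such a matrix is circulant, so $T=T_j$ for some~$j$. As $T$ has
minimum $4$, two non-proportional vectors of norm $4$ have product at
most $2$ in absolute value. Therefore $j_i\in\{-1,0,1\}$.

The form $T_j$ is invariant under $\omega=\zeta^3$, which we identify
with $e^{2\pi i/3}$. So it is the real part of a Hermitian form $H$ over
$\ZZ[\omega]$, linear in the first variable. We have $H(e_i,e_i)=4$ and
$H(e_i,e_{i+1})=-2\kappa_i$, where $\kappa_i=1+j_i\sqrt{-3}/3$. In the
basis $e_0,e_1,e_2$, remembering that $e_3=\omega e_0$, we find
\[
\det H=64-16\sum_{i=0}^2|\kappa_i|^2-16\re(\omega\kappa_0\kappa_1\kappa_2),
\qquad \det T_j=\tfrac{27}{64}(\det H)^2.
\]
These depend only on the unordered triple $j$, and the values are as
follows.
\[
\begin{array}{c|cc@{\qquad\quad}c|cc}
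j&3\det H&\det T_j&j&3\det H&\det T_j\\ \hline
(0,0,0)&72&243&(-1,0,0)&32&48\\
(1,0,0)&80&300&(1,-1,0)&48&108\\
(1,1,0)&80&300&(-1,-1,0)&-16&\\
(1,1,1)&64&192&(1,-1,-1)&0&\\
(1,1,-1)&64&192&(-1,-1,-1)&-64&
\end{array}
\]
The last three forms on the right are not positive definite. The first
two are excluded by Blichfeldt's value $\gamma_6^6=64/3$ of the Hermite
constant \cite[Chapter~1]{CS}, which says that a lattice of rank~$6$ and
minimum~$4$ has determinant at least $192$.

The five forms on the left are positive definite, since the leading
minors of $H$ are positive. For the last two, $\frac12T_j$ is integral,
is generated by vectors of norm $2$ and has determinant~$3$, so it
is~$E_6$. Finally let $T=T_{(1,1,0)}$ and put
\[
e_0'=e_7+e_8,\qquad e_1'=e_2,\qquad e_2'=-e_2-e_3,\qquad e'_{i+3}=\omega e_i'.
\]
Then $e_0',e_1',e_2'$ is a $\ZZ[\omega]$-basis of vectors of norm~$4$.
From the definition of $T_j$ we get $T(e_i',e'_{i+1})=-2$ for all $i$,
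and $T(e'_i,e'_{i+4})=0,1,1$ for $i=0,1,2$. So in this basis $T$ becomes
$T_{(1,0,0)}$.
\end{proof}

\begin{proposition}\label{rank3}
For small $t$ the Hessian of $\chi$ at $\tau_t$ has rank at least~$3$.
\end{proposition}

\begin{proof}
Write $T_j=T_0+\sum j_iU_i$. The $U_i$ are three linearly independent
even forms, permuted cyclically by $\rho$. For a complex symmetric form
$\sigma$ on $X$ put $y_i(\sigma)=\exp(\pi i\tr U_i\sigma)$. By
Lemma~\ref{face}, as $t\to0$,
\[
t^{-36}\,\chi\Big(\sigma+\frac{\log t}{2\pi i}Q\Big)\longrightarrow
\chi_0(\sigma)=\exp(\pi i\tr T_0\sigma)\,\Phi\big(y(\sigma)\big),
\]
where
\begin{multline*}
\Phi=a(T_0)+b\,(y_0+y_1+y_2+y_0y_1+y_1y_2+y_2y_0)\\
+d\,\Big(y_0y_1y_2+\frac{y_0y_1}{y_2}+\frac{y_1y_2}{y_0}+\frac{y_2y_0}{y_1}\Big),
\end{multline*}
with $b=a(T_{(1,0,0)})$ and $d=a(E_6(2))\neq0$. The convergence is
locally uniform in $\sigma$, so the derivatives converge too. By
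Proposition~\ref{singular} and Lemma~\ref{periods}, $\chi_0$ and its
first derivatives vanish at $\sigma_0$. It is now enough to show that
the Hessian of $\Phi$ at $y(\sigma_0)$ is nondegenerate.

Since $\sigma_0$ is half-integral and $U_i$ is even,
$y_i(\sigma_0)=\pm1$. The three signs are equal, because $\sigma_0$ is
$\rho$-invariant modulo integral forms. Call the common value
$\varepsilon$, and put $D_i=y_i\,\partial/\partial y_i$. At
$(\varepsilon,\varepsilon,\varepsilon)$ we have
\[
D_i\Phi=(2+\varepsilon)b+2\varepsilon d,\qquad
D_i^2\Phi=(2+\varepsilon)b+4\varepsilon d,\qquad
D_iD_k\Phi=b\quad(i\ne k).
\]
The first of these is zero. So $b=-2\varepsilon d/(2+\varepsilon)$ and
$D_i^2\Phi=2\varepsilon d$, and the eigenvalues of the matrix
$(D_iD_k\Phi)$ are $2\varepsilon d+2b$ and $2\varepsilon d-b$ (twice).
These are $2d$ and $-4d$ if $\varepsilon=-1$, and $2d/3$ and $8d/3$ if
$\varepsilon=1$. None of them is zero.
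\end{proof}

There is an independent check, which we do not need. If
$\varepsilon=-1$, the equation $\Phi=0$ forces $a(T_0)=4d$. The lattice
$T_0$ is $E_6^*(3)$, whose pointwise stabiliser in the automorphism
group of $\Lambda$ has order $486$. The count in Lemma~\ref{E6}
corresponds to a stabiliser of order $1536$. So for the form of
Section~\ref{leech}, Proposition~\ref{form} gives
$a(T_0)/d\equiv\frac{243}{192}\cdot\frac{1536}{486}=4\pmod{19}$.

\section{The discriminant of the Hessian}\label{discriminant}

Let $\cR_7^0\subset\cR_7$ be the open set where $C$ has no $g^1_4$. By
the description of the periods in Section~\ref{nikulin}, the
codifferential of the Prym map extends to a homomorphism
\[
\mu\colon\Sym^2\EE\longrightarrow\Omega^1_{\cU}(\log\Delta')
\]
between vector bundles of ranks $21$ and $18$.

\begin{lemma}\label{surjective}
The map $\mu$ is surjective on $\cR_7^0$ and at the general points of
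$\Delta'$ and $\Delta^\ram$. In particular $\cP$ has pure
dimension~$18$.
\end{lemma}

\begin{proof}
At a smooth cover given by a $2$-torsion line bundle $\eta$, the map
$\mu$ is the multiplication $\Sym^2H^0(K_C\otimes\eta)\to H^0(K_C^2)$:
see \cite{Beauville}. If $C$ has no $g^1_4$ then its Clifford index is
$3$. Also $K_C\otimes\eta$ is very ample, since otherwise
$\eta=\cO(x+y-z-w)$ and $|2x+2y|$ would move. A very ample line bundle
of degree at least $2g+1-\mathrm{Cliff}(C)$ is normally generated
\cite[Theorem~1]{GL}, so $\mu$ is surjective.

On a general pencil $\Xi$ the source of $\mu$ is $\cO(2)^{\oplus21}$. By
\eqref{classes} the target has degree $104-44-24=36$. The kernel has
rank $3$, hence degree at most $6$, and its degree is $42-36$ plus the
length of the cokernel. So $\mu$ is surjective all along $\Xi$, which
meets both $\Delta'$ and $\Delta^\ram$.
\end{proof}

\begin{proposition}\label{everywhere}
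The Hessian of $\chi$ has rank $3$ at the period matrix of every point
of $\cR_7^0$.
\end{proposition}

\begin{proof}
Let $D\subset\overline\cM_7$ be the closure of the divisor of curves
with a $g^1_4$. On irreducible curves its class is a positive multiple
of $15\lambda-2\delta_0$ \cite{HM}. We work on
$\cU^0=\cU\setminus\pi^{-1}(D)$.

On the open subset of $\cU^0\setminus\Delta''$ where $\mu$ is
surjective, its kernel $\cI$ is a vector bundle of rank $3$. By
\eqref{classes},
\[
c_1(\cI)=7\big(\lambda-\tfrac14\delta^\ram\big)-\big(13\lambda-\delta'-3\delta^\ram\big)
=-6\lambda+\delta'+\tfrac54\delta^\ram.
\]
By Lemma~\ref{derivatives} and Proposition~\ref{singular}, the Hessian
is a section of $\Sym^2(\Sym^2\EE)\otimes\cL$. It annihilates the
tangent directions to $\cP$, along which the first derivatives vanish
identically. So it lies in $\Sym^2\cI\otimes\cL$, and has rank at
most~$3$. Its discriminant is not identically zero, by
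Proposition~\ref{rank3}, and is a section of a line bundle of class
\[
2c_1(\cI)+3c_1(\cL)=30\lambda-4\delta'-8\delta^\ram.
\]
Let $Z$ be the closure in $\cU^0$ of the zero divisor of the
discriminant on $\cR_7^0$. We must show that $Z$ is empty. By
Lemma~\ref{surjective},
\[
[Z]=30\lambda-b'\delta'-b''\delta''-b^\ram\delta^\ram,
\qquad b'\ge4,\quad b^\ram\ge8,
\]
for some rational number $b''$.

To bound $b''$, recall that a general curve of genus $6$ lies in $|-2K|$
on the quintic del Pezzo surface. Take a general pencil in that linear
system, glue two of its base points, and take the Wirtinger covers.
Every member of the pencil is irreducible, and $7+20+4\cdot5=47$ of them
are nodal. We get a curve $\Xi''\subset\Delta''$ with
\[
\Xi''\cdot\lambda=6,\qquad\Xi''\cdot\delta'=47,\qquad
\Xi''\cdot\delta''=-2,\qquad\Xi''\cdot\delta^\ram=0.
\]
These curves cover a dense subset of $\Delta''$, so a general one lies
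in neither $\pi^{-1}(D)$ nor $Z$. It has degree $15\cdot6-2\cdot45=0$ on
$\pi^*D$, so it is contained in $\cU^0$. Therefore
$0\le Z\cdot\Xi''=180-47b'+2b''$, and $b''\ge4$.

By Mukai's theorem \cite{Mukai}, the curves of genus $7$ with no $g^1_4$
are the smooth linear sections of the spinor tenfold in $\PP^{15}$. They
are thus parametrised by an open subset of $\Gr(7,16)$. A general line
$B$ in this Grassmannian is a Lefschetz pencil on a K3 surface, with
$B\cdot\lambda=8$ and $B\cdot\delta_0=60$, so it does not meet $D$.
Using the degrees recalled in Section~\ref{nikulin} we obtain
\[
\pi_*[Z]\cdot B\le240\,(2^{14}-1)-60\,\big(4(2^{13}-2)+4+8\cdot2^{12}\big)=0.
\]
But if $Z$ were not empty, $\pi(Z)$ would give a nonzero effective
divisor in $\Gr(7,16)$. A general line meets this divisor at a point
corresponding to a smooth curve and is not contained in it, so
$\pi_*[Z]\cdot B$ would be positive.
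\end{proof}

\section{Conclusions}\label{conclusions}

Let $\Sigma\subset\HH_6$ be the analytic subspace defined by $\chi$ and
its $21$ first derivatives. It is invariant under $\Sp_{12}(\ZZ)$. The
main result follows by combining the last three sections.

\begin{theorem}\label{main}
Let $\chi$ be the theta series of Proposition~\ref{form}, or any
rootless cusp form of weight $14$ with $a(E_6(2))\ne0$.
\begin{enumerate}
\item The closure of the Prym locus in $\cA_6$ is an irreducible
component of the image of $\Sigma$.
\item Let $\tau$ be a period matrix of the Prym variety of a connected
\'etale double cover of a curve of genus $7$ with no $g^1_4$. Then near
$\tau$ the space $\Sigma$ is smooth and equal to $\cP$, and in suitable
local coordinates $\chi=u_1^2+u_2^2+u_3^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{singular} we have $\cP\subset\Sigma$. By
Proposition~\ref{everywhere}, three of the first derivatives of $\chi$
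have independent differentials at $\tau$. They define a smooth germ $W$
of dimension $18$, and $\cP\subset\Sigma\subset W$ as germs of analytic
spaces. Since $\cP$ has dimension $18$ at $\tau$ by
Lemma~\ref{surjective}, all three coincide. The normal form is the Morse
lemma with parameters. This proves the second statement, and the first
follows because $\cR_7$ is irreducible and $\cR_7^0$ is dense in it.
\end{proof}

\begin{corollary}
If $C$ is a curve of genus $7$ with no $g^1_4$ and $\eta$ is a
nontrivial $2$-torsion line bundle on $C$, then the Hessian of $\chi$
determines a smooth conic in the net of quadrics containing the
Prym-canonical curve $C\subset\PP^5$.
\end{corollary}

This is Proposition~\ref{everywhere} again, since the net is the
projectivised fibre of $\cI$. To turn Theorem~\ref{main} into a full
analogue of the theorem of Schottky and Igusa one would have to find all
the components of $\Sigma$, and we leave that question open.

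\end{document}
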